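\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cited}{Theorem}
\renewcommand{\thecited}{\Alph{cited}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Abb}{\mathbb A}
\newcommand{\Bsym}{\mathbb B}
\newcommand{\gbf}{\mathbf g}
\newcommand{\BV}{\mathrm{BV}}
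\newcommand{\BD}{\mathrm{BD}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\df}{def}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}

\title[The Federer--Vol'pert theorem in $\BV^\Acal$]{The Federer--Vol'pert theorem and an endpoint trace inequality for functions with bounded $\Acal$-variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q20, 26B30, 42B20}
\keywords{approximate continuity, bounded $\Acal$-variation, bounded deformation, elliptic operator, fine properties, jump set, trace inequality}

\begin{document}

\begin{abstract}
Let $\Acal$ be a complex-elliptic operator of order $k$ on $\R^n$, and suppose that $\Acal u$ is a measure. We prove that $\Hcal^{n-1}$-almost every point is a Lebesgue point or a jump point of $\nabla^{k-1}u$. This is new already for functions of bounded deformation, and it implies a conjecture of Arroyo-Rabasa and Skorobogatova. We also prove the Meyers--Ziemer inequality $\int|\nabla^{k-1}u|\dd\mu\le C\|\Acal u\|_{L^1}$ for all measures with $\mu(B_r)\le r^{n-1}$. No slicing is used. Both results hold for every elliptic operator whose symbol satisfies a hyperplane condition, which is weaker than complex-ellipticity and weaker than the mixing condition of the slicing theory. This condition is necessary when $k=1$ or $n=2$.
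\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$ be open, with $n\ge2$, and let $V,W$ be finite-dimensional euclidean spaces. We work in the space
\[
\BV^\Acal(\Omega)=\{u\in L^1(\Omega;V):\Acal u\text{ is a finite $W$-valued measure}\},
\]
where
\[
\Acal u=\sum_{|\alpha|=k}A_\alpha\partial^\alpha u,\qquad \Abb(\xi)=\sum_{|\alpha|=k}\xi^\alpha A_\alpha,\qquad A_\alpha\in\mathrm{Lin}(V;W).
\]
The operator is \emph{elliptic} if $\Abb(\xi)$ is injective for all $\xi\in\R^n\setminus\{0\}$, and \emph{complex-elliptic} if this holds for all $\xi\in\C^n\setminus\{0\}$. Our aim is to determine the size of the set of points at which a function in $\BV^\Acal$ is neither approximately continuous nor has a jump.

We first recall what is known, taking $k=1$ for simplicity. Write $S_u$ for the set of non-Lebesgue points of $u$ and $J_u\subset S_u$ for its jump set. For $u\in\BV$, the theorem of \textsc{Federer} and \textsc{Vol'pert} \cite[Thm.~3.78]{AFP} states that
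\begin{equation}\label{eq:FV}
\Hcal^{n-1}(S_u\setminus J_u)=0 .
\end{equation}
Its quantitative companion is the inequality of \textsc{Meyers \& Ziemer} \cite{MZ},
\begin{equation}\label{eq:MZ}
\int|u|\dd\mu\le C\,[\mu]\int|Du|\dd x,\qquad [\mu]:=\sup_{x,r}\frac{\mu(B_r(x))}{r^{n-1}},\qquad u\in C_c^\infty(\R^n).
\end{equation}
The classical proofs of both rest on the co-area formula, which has no analogue for the symmetric gradient $Eu$. In the space $\BD$ of functions of bounded deformation, \textsc{Kohn} \cite{Kohn} proved a capacitary estimate which shows that $S_u$ has dimension at most $n-1$. \textsc{Ambrosio, Coscia \& Dal Maso} \cite{ACD} used one-dimensional sections to prove $|Ev|(S_u\setminus J_u)=0$ for all $u,v\in\BD$. They left \eqref{eq:FV} open. Even the $\sigma$-finiteness of $\Hcal^{n-1}\mres S_u$ is recorded as a long-standing conjecture in \cite{AS}.

\textsc{Arroyo-Rabasa} \cite{AR20} identified the operators that admit one-dimensional slicing. They are those satisfying the mixing condition
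\begin{equation}\label{eq:mix}
\bigcap_{\dim\pi=n-1}\spn\{\im\Abb(\xi):\xi\in\pi\}=\{0\},\tag{$\mathfrak m$}
\end{equation}
where $\pi$ ranges over linear hyperplanes. For elliptic operators with \eqref{eq:mix} he proved a structure theorem, whose key point is
\begin{equation}\label{eq:weak}
|\Acal u|(S_u\setminus J_u)=0 .
\end{equation}
For $k\ge2$ he assumed complex-ellipticity in addition to \eqref{eq:mix}.

The mixing condition fails for natural complex-elliptic operators such as the deviatoric strain. For general complex-elliptic operators, Kohn's estimate was extended by \textsc{Diening \& Gmeineder} \cite{DG} and by \textsc{Arroyo-Rabasa \& Skorobogatova} \cite{AS}, and the latter conjectured \eqref{eq:weak}. Recently \textsc{Arroyo-Rabasa} \cite{AR26} showed that these operators satisfy
\begin{equation}\label{eq:h}
\bigcap_{\dim\pi=n-1}\ \bigcup_{\xi\in\pi}\im\Abb(\xi)=\{0\}.\tag{$\mathfrak h$}
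\end{equation}
By the work of \textsc{Arroyo-Rabasa, De Philippis, Hirsch \& Rindler} \cite{ADHR}, where this condition originates, it follows that $|\Acal u|\ll\Hcal^{n-1}$ and that the part of $\Acal u$ with positive $(n-1)$-density is rectifiable. This does not settle the continuity of $u$ at points of density zero. As for \eqref{eq:MZ}, \textsc{Gmeineder, Rai\c t\u a \& Van Schaftingen} \cite{GRVS} proved its analogues for measures of growth $r^{n-s}$ with $s<1$. At the endpoint $s=1$ they treated measures on hyperplanes, and they noted that the full inequality was known only for $\Acal=D^k$.

In this paper we prove \eqref{eq:FV} and \eqref{eq:MZ} for all elliptic operators satisfying \eqref{eq:h}, of any order. Thus, in the structure theorem of \cite{AR20}, the span in \eqref{eq:mix} may be replaced by a union, complex-ellipticity may be dropped, and \eqref{eq:weak} may be replaced by \eqref{eq:FV}.

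The proof has three steps.
\begin{enumerate}
\item Suppose that the polar of $\Acal u$ is close to a constant $P$ in a ball. By \eqref{eq:h}, there is a nonnegative kernel supported in a cone whose Fourier transform lives where $P\notin\im\Abb(\xi)$. An energy argument bounds the resulting conical potential of $|\Acal u|$ on most of the mass. This already yields \eqref{eq:weak}.
\item The polar of a general $\Acal u$ has no uniform regularity. We therefore replace $\Acal u$ by the minimizer of a penalized variation. Comparison with a mollification shows that its polar is almost constant on most small balls, and an induction on scales gives \eqref{eq:MZ}.
\item Frostman's lemma and \eqref{eq:MZ} upgrade \eqref{eq:weak} to \eqref{eq:FV}.
\end{enumerate}

Several ingredients come from earlier work. Playing an almost constant polar against ellipticity is the idea of \textsc{De Philippis \& Rindler} \cite{DPR}. Conical energies and their Fourier-analytic treatment are due to \textsc{Martikainen \& Orponen} \cite{MO} and \textsc{Chang \& Tolsa} \cite{CT}, and we use the theorem of \cite{CT,Dab} that they control singular integrals. The alternative between an almost constant polar and a loss of mass under averaging appears in the work of \textsc{Ayoush, Stolyarov \& Wojciechowski} \cite{ASW} and \textsc{Stolyarov} \cite{Sto}.

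\section{Statement of the main results}

Let $U\in L^1_\loc(\Omega)$. A point $x$ lies outside $S_U$ if $\fint_{B_r(x)}|U-z|\to0$ as $r\to0$, for some $z$. It lies in $J_U$ if there are $U^+\ne U^-$ and a unit vector $\nu_U$ such that the averages of $|U-U^\pm|$ over the half-balls $\{y\in B_r(x):\pm(y-x)\cdot\nu_U>0\}$ tend to zero.

If $\Acal$ is elliptic and $u\in\BV^\Acal(\Omega)$, then $U:=\nabla^{k-1}u$ is locally integrable. We set
\[
\Theta_u:=\Big\{x\in\Omega:\limsup_{r\to0}r^{1-n}|\Acal u|(B_r(x))>0\Big\}.
\]
Let $A$ be a linear map with $A(v\otimes\xi^{\otimes k})=\Abb(\xi)v$, so that $\Acal u=A(DU)$. We write $\Acal^au$ and $\Acal^su$ for the absolutely continuous and singular parts of $\Acal u$.

\begin{theorem}[Structural and fine properties]\label{thm:fine}
Let $\Acal$ be an elliptic operator of order $k$ satisfying \eqref{eq:h}, for instance a complex-elliptic operator. Let $u\in\BV^\Acal(\Omega)$ and $U=\nabla^{k-1}u$.
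\begin{enumerate}
\item[(i)] We have
\[
\Hcal^{n-1}(S_U\setminus J_U)=0 .
\]
The sets $S_U$, $J_U$ and $\Theta_u$ agree up to $\Hcal^{n-1}$-null sets and are countably $\Hcal^{n-1}$-rectifiable.
\item[(ii)] $|\Acal v|(S_U\setminus J_U)=0$ for all $v\in\BV^\Acal(\Omega)$.
\item[(iii)] The measure $\Acal u$ splits as
\[
\Acal u=\Acal^au+\Acal^su\mres(\Omega\setminus S_U)+A\big((U^+-U^-)\otimes\nu_U\big)\,\Hcal^{n-1}\mres J_U,
\]
and the middle term vanishes on sets that are $\sigma$-finite for $\Hcal^{n-1}$.
\end{enumerate}
\end{theorem}

Let $\Mcal U(x)=\sup_{r>0}\fint_{B_r(x)}|U|$ be the Hardy--Littlewood maximal function.

\begin{theorem}[Endpoint trace inequality]\label{thm:trace}
Let $\Acal$ be as in Theorem~\ref{thm:fine}. There is $C=C(\Acal)$ such that
\[
\int\Mcal(\nabla^{k-1}u)\dd\mu\le C\,[\mu]\,|\Acal u|(\R^n)
\]
for all $u\in\BV^\Acal(\R^n)$ and all positive Radon measures $\mu$ with $[\mu]<\infty$. In particular,
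\begin{equation}\label{eq:trace}
\int|\nabla^{k-1}u|\dd\mu\le C\,[\mu]\int|\Acal u|\dd x\qquad\text{for all }u\in C_c^\infty(\R^n;V).
\end{equation}
\end{theorem}

\begin{theorem}[Characterization]\label{thm:sharp}
Let $\Acal$ be elliptic, and assume that $k=1$ or $n=2$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\Acal$ satisfies \eqref{eq:h};
\item[(b)] $\Hcal^{n-1}(S_U\setminus J_U)=0$ for all $\Omega$ and all $u\in\BV^\Acal(\Omega)$;
\item[(c)] $|\Acal u|(S_U\setminus J_U)=0$ for all $\Omega$ and all $u\in\BV^\Acal(\Omega)$;
\item[(d)] inequality \eqref{eq:trace} holds with a constant independent of $u$ and $\mu$.
\end{enumerate}
\end{theorem}

For $k=1$, condition (a) is complex-ellipticity. For $n=2$, it is the cancellation condition $\bigcap_{\xi\ne0}\im\Abb(\xi)=\{0\}$ of \textsc{Van Schaftingen} \cite{VS}.

\begin{remark}
For every $k$ and $n$, each of (b), (c), (d) implies the strong cancellation condition of \cite{GRVS}:
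\begin{equation}\label{eq:sc}
\bigcap_{\xi\in\Xi\setminus\{0\}}\im\Abb(\xi)=\{0\}\quad\text{for every two-dimensional subspace }\Xi\subset\R^n;\tag{$\mathfrak s$}
\end{equation}
see Section~\ref{sec:counter}. When $k\ge2$ and $n\ge3$, we do not decide whether \eqref{eq:sc} can replace \eqref{eq:h}. The same gap is present in the dimensional estimates of \cite{ADHR}.
\end{remark}

\section{Preliminaries}

From now on $\Acal$ is elliptic. The constants $C$, and those implicit in $\lesssim$, depend only on $\Acal$ unless we say otherwise. Balls are open, $B_r=B_r(0)$, and $tB$ is the concentric dilate of $B$. For a measure $\nu$ we write $\|\nu\|$ for its total mass and
\[
\theta(\nu;x,r):=r^{1-n}|\nu|(B_r(x)).
\]
By \emph{rescaling} we mean replacing each measure $\nu$ by $E\mapsto r^{1-n}\nu(x+rE)$. This preserves $[\mu]$.

\subsection{Symbolic calculus}
Set
\[
\Abb^\dagger=(\Abb^*\Abb)^{-1}\Abb^*,\qquad \Pi=\mathrm{Id}-\Abb\Abb^\dagger,\qquad q=\det(\Abb^*\Abb),\qquad \Bsym=q\,\Pi .
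\]
For $\xi\ne0$, the map $\Pi(\xi)$ is the orthogonal projection onto $(\im\Abb(\xi))^\perp$. Moreover $\Bsym$ is a homogeneous polynomial with $\ker\Bsym(\xi)=\im\Abb(\xi)$. The associated operator $\Bcal$ satisfies $\Bcal\Acal=0$. A $W$-valued measure $F$ is called \emph{$\Bcal$-free} if $\Bcal F=0$.

Clearly \eqref{eq:mix} implies \eqref{eq:h}. The following is due to \cite{AR26}; we include a short proof.

\begin{lemma}\label{lem:C}
Complex-elliptic operators satisfy \eqref{eq:h}.
\end{lemma}

\begin{proof}
The complex tensors $Z=v\otimes\xi^{\otimes k}$ form an affine algebraic set, on which $|Z|\lesssim|A(Z)|$. For $P\neq0$, those with $A(Z)=P$ form a bounded complex affine algebraic set, which must be finite. So $P\in\im\Abb(\xi)$ for only finitely many lines $\R\xi$, and some hyperplane contains none of them.
\end{proof}

\subsection{Kernels}
A \emph{kernel} is a function that is smooth on $\R^n\setminus\{0\}$ and homogeneous of degree $1-n$. The Fourier transform $\hat g(\xi)=\int e^{-ix\cdot\xi}g(x)\dd x$ is an isomorphism from kernels onto smooth homogeneous functions of degree $-1$, and it preserves parity.

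Fix a radial $\phi\in C_c^\infty(B_3)$ with $\phi\ge0$, $\int\phi=1$ and $\phi>0$ on $\overline{B_2}$. Put $\phi_r=r^{-n}\phi(\cdot/r)$ and $g_r=g*\phi_r$, with $g_0=g$. For a kernel $g$, with constants depending on $g$,
\begin{gather}
|g_s(z)|\lesssim(s+|z|)^{1-n},\qquad|\nabla g_s(z)|\lesssim(s+|z|)^{-n},\label{eq:k1}\\
|g_s(z)-g_s*\phi_r(z)|\lesssim r(r+|z|)^{-n}\qquad\text{if }s+|z|\gtrsim r.\label{eq:k2}
\end{gather}
To see \eqref{eq:k2}, use the gradient bound when $|z|\ge6r$. When $|z|<6r$, both terms are $\lesssim r^{1-n}$. Summing over dyadic annuli gives
\begin{equation}\label{eq:k3}
\int r(r+|x-z|)^{-n}\dd|\nu|(z)\lesssim\sup_{t\ge r}\theta(\nu;x,t).
\end{equation}

Let $\Kcal$ be the real odd kernel with $\hat\Kcal(\xi)P=-i\,\Abb^\dagger(\xi)P\otimes\xi^{\otimes(k-1)}$. Taking Fourier transforms, we see that
\begin{equation}\label{eq:rep}
\nabla^{k-1}u=\Kcal*\Acal u\qquad\text{for all }u\in\BV^\Acal(\R^n).
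\end{equation}
For a finite $W$-valued measure $\nu$, define the lower semicontinuous function
\[
\Tcal\nu(x):=\sup_{r>0}\big(\theta(\nu;x,r)+|\Kcal_r*\nu(x)|\big).
\]

\subsection{Localization}
Fix $\chi\in C_c^\infty(B_4)$ with $0\le\chi\le1$ and $\chi=1$ on $B_3$. For $B=B_r(x)$, put
\[
\chi_B=\chi((\cdot-x)/r),\qquad F_B:=\chi_BF .
\]
If $B'$ is a ball of radius $r'$ with $4B'\subset3B$, then
\begin{equation}\label{eq:far}
|\Kcal*F_B-\Kcal*F_{B'}|\lesssim(r')^{1-n}|F|(4B)\qquad\text{on }B'.
\end{equation}

\begin{lemma}\label{lem:loc}
Let $B=B_1$, and let $F$ be $\Bcal$-free in $B_4$ with $m=|F|(B_4)<\infty$.
\begin{enumerate}
\item[(a)] Let $M$ be a matrix-valued symbol, smooth away from $0$ and homogeneous of degree $0$ or $-1$, with $M\Abb=0$. Then $M(D)F_B$ is smooth in $B_3$ and $\|M(D)F_B\|_{C^1(B_{5/2})}\le C_Mm$. Here $C_M$ depends on finitely many derivatives of $M$ on the unit sphere.
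\item[(b)] There are $w\in W^{k-1,1}_\loc(\R^n;V)$ and $f_0,f_1\in C^\infty(B_3)$ such that
\[
\Acal w=F+f_0,\qquad\nabla^{k-1}w=\Kcal*F_B+f_1\qquad\text{in }B_3,
\]
and $\|f_0\|_{C^1(B_{5/2})}+\|f_1\|_{L^\infty(B_3)}\lesssim m$. Moreover, for $j\le k-1$ and $|y|\le1$,
\[
\|\nabla^jw\|_{L^1(B_3)}\lesssim m,\qquad\|\nabla^jw(\cdot+y)-\nabla^jw\|_{L^1(B_2)}\lesssim|y|^{1/2}m,
\]
and $\int_{B_2}|\nabla^jw|\dd\mu\lesssim[\mu]\,m$ for $j\le k-2$ and $\mu\ll\Lcal^n$.
\item[(c)] If $F=\Acal u$ in $B_4$, then $\nabla^{k-1}u-\Kcal*F_B$ is smooth in $B_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\R^n)$ be radial and equal to $1$ near the origin.

(a) Since $\psi M$ is integrable with compact support, each derivative of $(\psi M)(D)F_B$ is bounded by a multiple of $m$. Since $M=M\Pi=q^{-1}M\Bsym$, the remaining part is a constant multiple of $\Psi*\Bcal F_B$, where $\hat\Psi=(1-\psi)M/q$. The distribution $\Psi$ is smooth away from the origin, and $\Bcal F_B$ vanishes in $B_3$. Given $\rho<3$, take a smooth $\beta$ that vanishes near $\overline{B_\rho}$ and equals $1$ near $\R^n\setminus B_3$. For $x\in B_\rho$, the value $\Psi*\Bcal F_B(x)$ is the pairing of $F_B$ with $\Bcal^*$ applied to the smooth function $\beta\,\Psi(x-\cdot)$. This proves (a).

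(b) Let $\hat\Phi=i^{-k}(1-\psi)\Abb^\dagger$ and $w=\Phi*F_B$. Then
\begin{align*}
\Acal w&=F_B-\Pi(D)F_B-\big(\psi(\mathrm{Id}-\Pi)\big)(D)F_B,\\
\nabla^{k-1}w&=\Kcal*F_B-(\psi\hat\Kcal)(D)F_B .
\end{align*}
Together with (a), this gives the claims on $f_0$ and $f_1$. The symbol of $\nabla^j\Phi$ has order $j-k$. Hence, on $B_{10}\setminus\{0\}$, we have $|\nabla^j\Phi|\lesssim|x|^{1-n}$ and $|\nabla^{j+1}\Phi|\lesssim|x|^{-n}$ for $j\le k-1$, and $|\nabla^j\Phi|\lesssim|x|^{3/2-n}$ for $j\le k-2$. The remaining estimates follow from Fubini's theorem.

(c) The function $\Acal^*\Acal(u-w)=-\Acal^*f_0$ is smooth in $B_3$, and $\Acal^*\Acal$ is an elliptic square system. So $u-w$ is smooth there.
\end{proof}

\subsection{Singular integrals and rectifiability}
We use three known theorems. For a unit vector $e$ and $0<\alpha<1$, let
\[
X(e,\alpha)=\{z:\dist(z,\R e)<\alpha|z|\}.
\]

\begin{cited}[\cite{CT,Dab,NTV}]\label{thm:A}
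Let $\sigma$ be a finite positive measure such that, for all $x\in\supp\sigma$,
\[
\sup_{r>0}\theta(\sigma;x,r)\le\Lambda,\qquad\int_{x+X(e,\alpha)}|x-y|^{1-n}\dd\sigma(y)\le\Lambda .
\]
Then $\sigma(\{\Tcal\nu>L\})\le C(\alpha,\Lambda,\Kcal)\,\|\nu\|/L$ for all finite measures $\nu$ and all $L>0$.
\end{cited}

Indeed, the hypotheses give
\[
\int_0^\infty\Big(\frac{\sigma(B_r(x)\cap(x+X(e,\alpha)))}{r^{n-1}}\Big)^2\frac{\dd r}r\le\Lambda^2\qquad\text{on }\supp\sigma .
\]
By the theorem in \cite[\S1.3]{Dab}, which extends \cite[Thm.~10.2]{CT}, this bound and the growth condition imply that the singular integral with the odd kernel $\Kcal$ is bounded on $L^2(\sigma)$. Its norm depends only on $\alpha,\Lambda,\Kcal$. The maximal truncated operator then maps finite measures to $L^{1,\infty}(\sigma)$ \cite{NTV}, \cite[Thm.~2.21]{Tbook}. The same is true of $\nu\mapsto\sup_r\theta(\nu;\cdot,r)$, by Vitali's covering lemma. By \eqref{eq:k1}--\eqref{eq:k3}, these two operators dominate $\Tcal$.

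\begin{cited}[{\cite[Cor.~1.4, Thm.~1.5]{ADHR}}]\label{thm:B}
Assume \eqref{eq:h} and let $u\in\BV^\Acal(\Omega)$. Then $|\Acal u|\ll\Hcal^{n-1}$, and $\Acal u\mres\Theta_u=Q\,\Hcal^{n-1}\mres R$ for a countably $\Hcal^{n-1}$-rectifiable set $R$ and a Borel map $Q:R\to W\setminus\{0\}$.
\end{cited}

Here \cite{ADHR} is applied to $\Bcal$, whose $(n-1)$-wave cone is the left-hand side of \eqref{eq:h}.

\begin{cited}[see \cite{Tjump}]\label{thm:C}
If $R$ is countably $\Hcal^{n-1}$-rectifiable and $\nu$ is a finite measure, then $\lim_{r\to0}\int_{|x-z|>r}\Kcal(x-z)\dd\nu(z)$ exists for $\Hcal^{n-1}$-almost every $x\in R$.
\end{cited}

\section{Measures with almost constant polar}

In this section and the next two we assume \eqref{eq:h}. We begin with the algebraic construction that takes the place of slicing.

\begin{lemma}\label{lem:kernel}
There is $\alpha>0$ with the following property. For each unit vector $P\in W$ there are a unit vector $e\in\R^n$, an even kernel $g\ge0$ and an even $W$-valued kernel $\gbf$ such that
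\[
g(z)=|z|^{1-n}\ \text{on }X(e,\alpha),\qquad \gbf\cdot P=g,\qquad|\hat\gbf|\lesssim\hat g,\qquad\hat\gbf(\xi)\perp\im\Abb(\xi).
\]
The derivatives of $g$, $\gbf$ and $\hat\gbf$ on the unit sphere are bounded independently of $P$.
\end{lemma}

\begin{proof}
By \eqref{eq:h}, for each unit $P$ there is $e$ with $\Pi(\xi)P\ne0$ for all unit $\xi\perp e$. By continuity and compactness, there is $\alpha\in(0,1/4)$ such that for each unit $P$ we can choose $e$ with
\[
|\Pi(\xi)P|\ge\alpha\qquad\text{whenever }|\xi\cdot e|\le3\alpha|\xi|,\ \xi\ne0 .
\]
Let $b\ge0$ be a smooth even function on the unit sphere $\mathbf S^{n-1}$, equal to $1$ on $X(e,\alpha)$ and supported in $X(e,2\alpha)$. We take the same $b$ for all $e$, up to rotation. Put $g(z)=|z|^{1-n}b(z/|z|)$. In polar coordinates, $g$ is a superposition of length measures on lines through the origin, so
\[
\hat g(\xi)=\frac{c_n}{|\xi|}\int_{\mathbf S^{n-1}\cap\xi^\perp}b\dd\Hcal^{n-2}\ge0 .
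\]
This vanishes unless $|\xi\cdot e|\le2\alpha|\xi|$. It remains to set $\hat\gbf=\hat g\,\Pi P/|\Pi P|^2$.
\end{proof}

\begin{proposition}\label{prop:flat}
Let $B$ be a ball of radius $r$, let $F$ be a finite $\Bcal$-free measure on $4B$, and put $\vartheta=r^{1-n}|F|(4B)$. For all unit vectors $P\in W$ and all $L>0$,
\[
|F|\big(\{x\in2B:\Tcal F_B(x)>L\vartheta\}\big)\lesssim\big|F-P|F|\big|(4B)+\frac{|F|(4B)}L .
\]
\end{proposition}

\begin{proof}
We may assume that $B=B_1$ and $|F|(B_4)=1$. Write
\[
\lambda=\chi|F|,\qquad G=F_B-P\lambda,\qquad\eps=\|G\| .
\]
Then $|G|\le2\lambda$ and $\eps\le|F-P|F||(B_4)$. With $g,\gbf$ from Lemma~\ref{lem:kernel}, put
\[
p(x,t)=g_t*\lambda(x).
\]
Since $\phi>0$ on $\overline{B_2}$, we have $g_t\gtrsim t^{1-n}$ on $B_t$. Therefore
\begin{equation}\label{eq:p}
\theta(\lambda;x,t)\lesssim p(x,t)\lesssim t^{1-n}.
\end{equation}
Let $K$ be a large constant, to be fixed in terms of $\Acal$ only; the implicit constants in Steps 1--3 do not depend on $K$. The main task is to show that
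\begin{equation}\label{eq:H}
\lambda(H)\lesssim\eps,\qquad\text{where }H:=\Big\{x\in B_2:\sup_{t>0}p(x,t)>K\Big\}.
\end{equation}

\emph{Step 1. Two stopping radii.} Fix $\delta>0$. With $\sup\emptyset=0$, define the lower semicontinuous functions
\[
s(x)=\sup\{t:p(x,t)>K\},\qquad\ell(x)=\max\big\{\delta,\ \sup\{t:p(x,t)>2K\}\big\}.
\]
Let $H_\delta=\{x\in B_2:s(x)>\delta\}$ and $a=\lambda(H_\delta)$. By \eqref{eq:p}, $s\le1/6$ if $K$ is large. By continuity,
\[
p(x,s(x))=K\quad\text{on }H_\delta,\qquad p(x,\ell(x))\le2K\quad\text{everywhere}.
\]
Also $p(x,t)\le2K$ for all $t$ beyond either radius. Hence \eqref{eq:k3} and \eqref{eq:p} give
\begin{equation}\label{eq:tail}
\int t(t+|x-z|)^{-n}\dd\lambda(z)\lesssim K\qquad\text{for }t=s(x)>0\text{ and for }t=\ell(x).
\end{equation}
We claim that
\begin{equation}\label{eq:sep}
s(x)+|x-y|\gtrsim\ell(y)\qquad\text{for all }x\in H_\delta,\ y\in\R^n .
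\end{equation}
This is clear if $\ell(y)=\delta$. Otherwise $p(y,\ell(y))=2K$. By \eqref{eq:k1} and \eqref{eq:tail}, the gradient of $p(\cdot,\ell(y))$ is $\lesssim K/\ell(y)$ on $B_{\ell(y)}(y)$. So there is $c>0$ such that $|x-y|\le c\,\ell(y)$ implies $p(x,\ell(y))>K$, and then $s(x)\ge\ell(y)$. This proves \eqref{eq:sep}.

\emph{Step 2. Energy bounds.} Define the smooth compactly supported functions
\[
\eta=\int_{H_\delta}\phi_{s(x)}(\cdot-x)\dd\lambda(x),\qquad\tilde G=\int\phi_{\ell(y)}(\cdot-y)\dd G(y).
\]
Note that $\eta\ge0$, $\int\eta=a$, and $\eta=0$ outside $B_{5/2}$. Consider the energy
\[
\Ecal(f)=\iint g(x-y)\,f(x)\cdot f(y)\dd x\dd y=(2\pi)^{-n}\int\hat g\,|\hat f|^2 .
\]
For $0<t'\le t$, \eqref{eq:k1} gives $g_t*\phi_{t'}(z)\le g_t(z)+Ct(t+|z|)^{-n}$. By symmetry and \eqref{eq:tail},
\begin{align*}
\Ecal(\eta)&\le2\int_{H_\delta}\int_{H_\delta\cap\{s\le s(x)\}}g_{s(x)}*\phi_{s(y)}(x-y)\dd\lambda(y)\dd\lambda(x)\\
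&\le2\int_{H_\delta}\big(p(x,s(x))+CK\big)\dd\lambda(x)\lesssim Ka .
\end{align*}
We argue in the same way with $\ell$ in place of $s$, using $g\ge0$ and, in the inner integral, $|G|\le2\lambda$. This gives
\[
\Ecal(\tilde G)\le2\int\big(2p(x,\ell(x))+CK\big)\dd|G|(x)\lesssim K\eps .
\]

\emph{Step 3. Use of the equation.} Below, convolution with $\gbf$ includes the scalar product in $W$. Since $g*\lambda=\gbf*(P\lambda)$, we have
\[
Ka=\int\eta\,(g*\lambda)=\int\eta\,(\gbf*F_B)-\int\eta\,(\gbf*\tilde G)-\int\eta\,\big(\gbf*(G-\tilde G)\big).
\]
The first term on the right is $O(a)$, by Lemma~\ref{lem:loc}(a). By Plancherel's theorem and $|\hat\gbf|\lesssim\hat g$, the second is at most
\[
C\,\Ecal(\eta)^{1/2}\Ecal(\tilde G)^{1/2}\lesssim K\sqrt{a\eps}
\]
in absolute value. By \eqref{eq:sep}, \eqref{eq:k2} and \eqref{eq:tail}, the third is bounded by
\begin{multline*}
\int\!\!\int_{H_\delta}\big|\gbf_{s(x)}-\gbf_{s(x)}*\phi_{\ell(y)}\big|(x-y)\dd\lambda(x)\dd|G|(y)\\
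\lesssim\iint\frac{\ell(y)}{(\ell(y)+|x-y|)^n}\dd\lambda(x)\dd|G|(y)\lesssim K\eps .
\end{multline*}
Altogether,
\[
Ka\le Ca+CK\sqrt{a\eps}+CK\eps .
\]
We now fix $K\ge2C$ and obtain $a\lesssim\eps$. Letting $\delta\to0$ proves \eqref{eq:H}.

\emph{Step 4. Conclusion.} Let $\sigma=\lambda\mres(B_2\setminus H)$. By continuity, $p(x,t)\le K$ for all $x\in\supp\sigma$ and $t>0$. By \eqref{eq:p} and Fatou's lemma, $\sigma$ satisfies the hypotheses of Theorem~\ref{thm:A} with $\Lambda\lesssim K$. Therefore $\sigma(\{\Tcal F_B>L\})\lesssim1/L$. Since $\lambda=|F|$ on $B_2$, this and \eqref{eq:H} give the assertion.
\end{proof}

\section{Proof of the trace inequality}

Until Subsection~\ref{sec:max}, $\mu$ is a positive measure with a bounded, compactly supported density and $[\mu]\le1$. No constant will depend on the bound for the density.

Given a finite $\Bcal$-free measure $F$ on $\R^n$, let $\Gamma(R)$ be the least constant such that
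\[
\int_B|\Kcal*F_B|\dd\mu\le\Gamma(R)\,|F|(4B)\qquad\text{for all balls $B$ of radius at most }R .
\]
By Fubini's theorem,
\begin{equation}\label{eq:start}
\Gamma(R)\lesssim R\,\|\mathrm d\mu/\mathrm dx\|_\infty .
\end{equation}
We measure the oscillation of the polar of $F$ by the \emph{defect}
\[
\df(B):=|F|(B)-|F(B)| .
\]
Choose a unit vector $P$ with $P\cdot F(B)=|F(B)|$. Since $|z-P|^2=2(1-z\cdot P)$ for unit vectors $z$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:def}
\big|F-P|F|\big|(B)\le\big(2|F|(B)\df(B)\big)^{1/2}.
\end{equation}

\subsection{A recursive estimate}

\begin{lemma}\label{lem:rec}
There is $L_0=L_0(\Acal)$ such that, for all $L\ge L_0$ and all balls $B$ of radius $r$,
\[
\int_B|\Kcal*F_B|\dd\mu\lesssim L\,|F|(4B)+\Gamma(r)\Big(\frac{|F|(4B)}L+\big(|F|(4B)\df(4B)\big)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
After rescaling and normalizing, $B=B_1$ and $|F|(B_4)=1$. The set $O=\{\Tcal F_B>L\}$ is open. Since $\Tcal F_B\lesssim|\cdot|^{1-n}*|F_B|$, we have $\Lcal^n(O\cap B_2)\lesssim1/L$. So, if $L_0$ is large, $d(x):=\dist(x,\R^n\setminus O)\le1$ on $B_1$.

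Take a Whitney covering of $O\cap B_1$ by balls $B^i=B_{d_i/8}(x_i)$, where $x_i\in O\cap B_1$ and $d_i=d(x_i)$. The balls $4B^i$ lie in $O\cap B_2$ and have bounded overlap. Choose $z_i\notin O$ with $|z_i-x_i|=d_i$. For $y\in B^i$ and all $z$,
\[
\big|(1-\chi_{B^i}(z))\Kcal(y-z)-\Kcal_{d_i}(z_i-z)\big|\lesssim d_i(d_i+|z_i-z|)^{-n}.
\]
Indeed, both terms are $\lesssim d_i^{1-n}$ when $|z_i-z|\le10d_i$, and the gradient bound applies otherwise. Integrating against $F_B$ and using \eqref{eq:k3}, we get
\[
|\Kcal*F_B-\Kcal*F_{B^i}|\lesssim\Tcal F_B(z_i)\le L\qquad\text{on }B^i .
\]
Also $|\Kcal*F_B|\le L$ almost everywhere outside $O$. Since $\mu\ll\Lcal^n$ and $\mu(B_2)\lesssim1$,
\[
\int_B|\Kcal*F_B|\dd\mu\lesssim L+\sum_i\int_{B^i}|\Kcal*F_{B^i}|\dd\mu\lesssim L+\Gamma(1)\,|F|(O\cap B_2).
\]
Now apply Proposition~\ref{prop:flat} and \eqref{eq:def}.
\end{proof}

\subsection{Almost minimizers}
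Let $\tau>0$. We call a finite $\Bcal$-free measure $F$ on $\R^n$ \emph{$\tau$-minimal} if
\begin{equation}\label{eq:min}
\|F\|\le\|F+\Acal\varphi\|+\tau\int|\nabla^{k-1}\varphi|\dd\mu
\end{equation}
for all compactly supported $\varphi\in\BV^\Acal(\R^n)$. This property is preserved when $F$ and $\mu$ are rescaled, and when $F$ is multiplied by a constant.

\begin{lemma}\label{lem:defect}
Let $F$ be $\tau$-minimal with $|F|(B_4)=1$. For $0<t\le1/4$,
\[
\frac1{\Lcal^n(B_t)}\int_{B_{3/2}}\df(B_t(y))\dd y\lesssim t^{1/2}+\tau\big(t^{-n}+\Gamma(1/2)\big).
\]
\end{lemma}

\begin{proof}
Let $B=B_1$, and let $w,f_0$ be given by Lemma~\ref{lem:loc}(b). Put $h=1_{B_t}/\Lcal^n(B_t)$. Fix $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{3/2}$. We test \eqref{eq:min} with
\[
\varphi=\zeta\,(h*w-w).
\]
We have
\[
F+\Acal\varphi=(1-\zeta)F+\zeta\,h*F+\zeta\,(h*f_0-f_0)+[\Acal,\zeta](h*w-w).
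\]
The commutator has order at most $k-1$. So, by Lemma~\ref{lem:loc}(b), the last two terms have $L^1$ norm $\lesssim t^{1/2}$. Moreover $\int\zeta\,h*|F|\dd x\le\int\zeta\dd|F|+Ct$. Hence
\[
\|F+\Acal\varphi\|-\|F\|\le-\int\zeta\,\big(h*|F|-|h*F|\big)\dd y+Ct^{1/2}.
\]
The expression in parentheses equals $\df(B_t(y))/\Lcal^n(B_t)\ge0$.

It remains to show that $\int|\nabla^{k-1}\varphi|\dd\mu\lesssim t^{-n}+\Gamma(1/2)$. We expand by the Leibniz rule. For $j\le k-1$ we have $|\nabla^j(h*w)|\lesssim t^{-n}$ on $B_2$. The terms containing $\nabla^jw$ with $j\le k-2$, and the term containing $f_1$, contribute $O(1)$. Finally, cover $B_2$ by boundedly many balls of radius $1/4$ centered in $B_2$. Then \eqref{eq:far} gives $\int_{B_2}|\Kcal*F_B|\dd\mu\lesssim1+\Gamma(1/2)$.
\end{proof}

\begin{proposition}\label{prop:min}
There are $\tau,\Gamma_0>0$, depending only on $\Acal$, such that every $\tau$-minimal $F$ satisfies
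\[
\int|\Kcal*F|\dd\mu\le\Gamma_0\|F\| .
\]
\end{proposition}

\begin{proof}
Let $R>0$ and $\gamma=\Gamma(R/2)$. Let $B$ be a ball of radius at most $R$ with $|F|(4B)>0$. We rescale and normalize so that $B=B_1$ and $|F|(B_4)=1$. After this, $\Gamma(1/2)\le\gamma$.

For $0<t\le1/4$ put $B^y=B_{t/4}(y)$. By Fubini's theorem and \eqref{eq:far},
\[
\int_B|\Kcal*F_B|\dd\mu\lesssim t^{1-n}+\frac1{\Lcal^n(B_t)}\int_{B_{3/2}}\int_{B^y}|\Kcal*F_{B^y}|\dd\mu\dd y .
\]
Apply Lemma~\ref{lem:rec} to each $B^y$, noting that $4B^y=B_t(y)$ and
\[
\frac1{\Lcal^n(B_t)}\int_{B_{3/2}}|F|(B_t(y))\dd y\le1 .
\]
Then use the Cauchy--Schwarz inequality in $y$ and Lemma~\ref{lem:defect}. Taking the supremum over $B$, we obtain
\[
\Gamma(R)\le C_*\big(t^{1-n}+L\big)+C_*\Big(L^{-1}+t^{1/4}+\sqrt{\tau(t^{-n}+\gamma)}\Big)\gamma
\]
for all $L\ge L_0$, with $C_*=C_*(\Acal)$.

Choose $L$ and $t$ so that $C_*(L^{-1}+t^{1/4})\le1/4$. Put $\Gamma_0=2C_*(t^{1-n}+L)$. Then choose $\tau$ so that $C_*\sqrt{\tau(t^{-n}+\Gamma_0)}\le1/4$. With these choices,
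\[
\Gamma(R/2)\le\Gamma_0\quad\Longrightarrow\quad\Gamma(R)\le\Gamma_0 .
\]
By \eqref{eq:start}, $\Gamma(R)\le\Gamma_0$ for small $R$, and hence for all $R$. Finally, $\Kcal*F-\Kcal*F_{B_R}\to0$ uniformly on $\supp\mu$ as $R\to\infty$.
\end{proof}

\begin{proposition}\label{prop:global}
Every finite $\Bcal$-free measure $F_0$ on $\R^n$ satisfies
\[
\int|\Kcal*F_0|\dd\mu\lesssim\|F_0\| .
\]
\end{proposition}

\begin{proof}
With $\tau$ from Proposition~\ref{prop:min}, consider the functional
\[
\mathcal J(F)=\|F\|+\tau\int|\Kcal*(F_0-F)|\dd\mu
\]
on the weak-$*$ closed space of finite $\Bcal$-free measures. For bounded $f$, the convolution of $\Kcal$ with $f\mu$ is continuous and vanishes at infinity. So the second term is a supremum of weak-$*$ continuous affine functionals. Thus $\mathcal J$ is coercive and weak-$*$ lower semicontinuous, and it has a minimizer $F$.

By \eqref{eq:rep} and the triangle inequality, $\mathcal J(F)\le\mathcal J(F+\Acal\varphi)$ implies \eqref{eq:min}. Since $\mathcal J(F)\le\mathcal J(F_0)=\|F_0\|$, Proposition~\ref{prop:min} yields
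\[
\int|\Kcal*F_0|\dd\mu\le\int|\Kcal*F|\dd\mu+\int|\Kcal*(F_0-F)|\dd\mu\le(\Gamma_0+\tau^{-1})\|F_0\| .\qedhere
\]
\end{proof}

\subsection{General measures}\label{sec:max}

\begin{lemma}\label{lem:max}
Let $f\in L^1_\loc(\R^n)$ satisfy $\int|f|\dd\mu'\le N[\mu']$ for all positive $\mu'$ with bounded, compactly supported density. Then $\int\Mcal f\dd\mu\lesssim N[\mu]$ for all positive Radon measures $\mu$ with $[\mu]<\infty$.
\end{lemma}

\begin{proof}
By monotone convergence, it suffices to bound $\int\fint_{B_{\rho(x)}(x)}|f|\dd y\dd\mu(x)$ when $\mu$ has compact support and $\rho$ is a positive Borel function taking finitely many values. This integral equals $\int|f|\dd\mu'$, where $\mu'$ has the bounded, compactly supported density
\[
\int\Lcal^n(B_{\rho(x)})^{-1}\,1_{B_{\rho(x)}(x)}\dd\mu(x).
\]
Separating the points with $\rho(x)\le t$ from those with $2^{j-1}t<\rho(x)\le2^jt$, $j\ge1$, we find
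\[
\mu'(B_t(z))\lesssim\sum_{j\ge0}2^{-jn}\mu(B_{2^{j+1}t}(z))\lesssim[\mu]\,t^{n-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Combine \eqref{eq:rep}, Proposition~\ref{prop:global} with $F_0=\Acal u$, and Lemma~\ref{lem:max}.
\end{proof}

\begin{corollary}\label{cor:local}
If $F$ is a finite $\Bcal$-free measure on $4B$ and $[\mu]<\infty$, then
\[
\int\Mcal\big(1_B\,\Kcal*F_B\big)\dd\mu\lesssim[\mu]\,|F|(4B).
\]
\end{corollary}

\begin{proof}
Rescale so that $B=B_1$, and take $w$ and $\zeta$ as in the proof of Lemma~\ref{lem:defect}. By Lemma~\ref{lem:loc}(b), we have $\|\Acal(\zeta w)\|\lesssim|F|(B_4)$, and $|\nabla^{k-1}(\zeta w)-\Kcal*F_B|\lesssim|F|(B_4)$ on $B$. Apply Proposition~\ref{prop:global} to $\Acal(\zeta w)$, and then Lemma~\ref{lem:max}.
\end{proof}

\section{Analysis of Lebesgue points}

Let $u\in\BV^\Acal(\Omega)$, $F=\Acal u$ and $U=\nabla^{k-1}u$. Define the Borel function
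\[
\omega(x)=\inf_z\,\limsup_{\rho\to0}\fint_{B_\rho(x)}|U-z|\dd y .
\]
If $\omega(x)=0$, then any minimizing sequence of vectors $z$ is Cauchy, and its limit is the approximate limit of $U$ at $x$. Thus $S_U=\{\omega>0\}$.

Let $4B\Subset\Omega$ and $x\in B$. By Lemma~\ref{lem:loc}(c), $\omega(x)\le\limsup_{\rho\to0}\fint_{B_\rho(x)}|\Kcal*F_B|$. Moreover,
\[
\fint_{B_\rho(x)}|\Kcal(y-z)-\Kcal_\rho(x-z)|\dd y\lesssim\rho(\rho+|x-z|)^{-n}.
\]
Together with \eqref{eq:k3}, this gives two bounds on $B$:
\begin{equation}\label{eq:omega}
\omega\lesssim\Tcal F_B,\qquad\omega\le\Mcal(1_B\,\Kcal*F_B).
\end{equation}

\subsection{Points of density zero}

\begin{proposition}\label{prop:zero}
$\Hcal^{n-1}(S_U\setminus\Theta_u)=0$.
\end{proposition}

\begin{proof}
Fix $t>0$ and let $Z=\{x\in\Omega\setminus\Theta_u:\omega(x)>t\}$. It suffices to show that $\Hcal^{n-1}(Z)=0$.

\emph{Step 1. $|F|(Z)=0$.} Suppose not. By the Besicovitch differentiation theorem, there is $x_0\in Z\cap\supp|F|$ with the following properties:
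\begin{itemize}
\item $x_0$ is a point of $|F|$-density one of $Z$;
\item $x_0$ is an $|F|$-Lebesgue point of the polar of $F$, with value a unit vector $P$;
\item $\liminf_{r\to0}r^{-n}|F|(B_r(x_0))>0$.
\end{itemize}
The last property gives radii $r_i\to0$ such that the balls $B^i=B_{r_i}(x_0)$ satisfy $|F|(4B^i)\le4^{n+1}|F|(B^i)$. Since $x_0\notin\Theta_u$, we have $\vartheta_i:=r_i^{1-n}|F|(4B^i)\to0$.

Fix $L$. For large $i$, the first bound in \eqref{eq:omega} shows that $Z\cap B^i\subset\{\Tcal F_{B^i}>L\vartheta_i\}$. By Proposition~\ref{prop:flat},
\[
(1-o(1))\,|F|(B^i)=|F|(Z\cap B^i)\lesssim\big(o(1)+L^{-1}\big)|F|(B^i).
\]
This is impossible if $L$ is large.

\emph{Step 2. $\Hcal^{n-1}(Z)=0$.} Suppose not. Frostman's lemma \cite[Thm.~8.8]{Mat} gives a nonzero measure $\mu$ with $[\mu]\le1$ and compact support in $Z$. Let $\eps>0$. By Step 1, there is an open set $O$ with $\supp\mu\subset O\Subset\Omega$ and $|F|(O)<\eps$. Cover $\supp\mu$ by finitely many balls $B^i$ of the same radius, such that the balls $4B^i$ lie in $O$ and have bounded overlap. By the second bound in \eqref{eq:omega} and Corollary~\ref{cor:local},
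\[
t\|\mu\|\le\sum_i\int_{B^i}\omega\dd\mu\lesssim\sum_i|F|(4B^i)\lesssim\eps .
\]
Letting $\eps\to0$ gives a contradiction.
\end{proof}

\subsection{Points of positive density}
For complex-elliptic operators, the next statement is essentially known \cite{AS,AR26}. We need an argument that uses only \eqref{eq:h}.

\begin{proposition}\label{prop:jump}
$\Hcal^{n-1}(\Theta_u\setminus J_U)=0$, and
\[
F\mres\Theta_u=A\big((U^+-U^-)\otimes\nu_U\big)\,\Hcal^{n-1}\mres(J_U\cap\Theta_u).
\]
\end{proposition}

\begin{proof}
Fix a ball $B$ with $4B\Subset\Omega$, and let $R,Q$ be given by Theorem~\ref{thm:B}. Recall that $\Hcal^{n-1}\mres\Theta_u\ll|F|$ \cite[Thm.~2.56]{AFP}. So $\Hcal^{n-1}$-almost every $x\in\Theta_u\cap B$ lies in $R$ and has the following two properties.

First, the rescalings $F^r(E)=r^{1-n}F_B(x+rE)$ satisfy
\[
F^r\overset*\rightharpoonup Q(x)\,\Hcal^{n-1}\mres\nu^\perp,\qquad|F^r|\overset*\rightharpoonup|Q(x)|\,\Hcal^{n-1}\mres\nu^\perp
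\]
for a unit vector $\nu$ \cite[Thm.~2.83]{AFP}. In particular, $|F^r|(B_\rho)\le C_x\rho^{n-1}$ for all $r,\rho>0$. Second, by Theorem~\ref{thm:C}, the vectors $c_r=\int_{|x-z|>r}\Kcal(x-z)\dd F_B(z)$ converge as $r\to0$.

At such a point, write
\[
\Kcal*F_B(x+ry)-c_r=\int\big(\Kcal(y-z)-1_{\{|z|>1\}}\Kcal(-z)\big)\dd F^r(z).
\]
For bounded $y$ the integrand is $O(|z|^{-n})$ at infinity, so the tails of the integral are small uniformly in $r$. On bounded sets, convolution with $\Kcal$ turns weak-$*$ convergence into $L^1_\loc$ convergence. Also, the limit of $|F^r|$ gives no mass to the unit sphere. Since $\Kcal$ is odd, the right-hand side therefore converges in $L^1_\loc$ to
\[
U_0(y)=\lim_{\rho\to\infty}\int_{\nu^\perp\cap B_\rho}\Kcal(y-z)Q(x)\dd\Hcal^{n-1}(z).
\]
The function $U_0$ is odd, homogeneous of degree $0$, and invariant under translations along $\nu^\perp$. So $U_0=\pm a$ on $\{\pm y\cdot\nu>0\}$, for some $a$.

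By Lemma~\ref{lem:loc}(c), $U(x+r\,\cdot)$ converges in $L^1_\loc$ to $U_0$ plus a constant. Passing to the limit in $A(DU)=F$ gives $A(2a\otimes\nu)=Q(x)\ne0$. Thus $a\ne0$, and $x\in J_U$ with $\nu_U=\nu$ and $U^+-U^-=2a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fine}]
Since $J_U\subset S_U$, Propositions~\ref{prop:zero} and~\ref{prop:jump} show that $S_U$, $J_U$ and $\Theta_u$ agree up to $\Hcal^{n-1}$-null sets. They are contained in $R$ up to a null set, which proves (i). By Theorem~\ref{thm:B}, $|\Acal v|\ll\Hcal^{n-1}$ for all $v\in\BV^\Acal(\Omega)$. This gives (ii) and, with Proposition~\ref{prop:jump}, the splitting in (iii). The middle term there is concentrated outside $\Theta_u$, where the upper $(n-1)$-density of $|F|$ is zero. It therefore vanishes on sets of finite $\Hcal^{n-1}$-measure \cite[Thm.~2.56]{AFP}.
\end{proof}

\section{Applications}

\subsection{Functions of bounded deformation}
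The symmetric gradient is complex-elliptic. Hence $\Hcal^{n-1}(S_u\setminus J_u)=0$ for every $u\in\BD(\Omega)$, and
\[
\int|u|\dd\mu\le C_n[\mu]\int|Eu|\dd x\qquad\text{for all }u\in C_c^\infty(\R^n;\R^n).
\]
In particular, the averages $\fint_{B_r(x)}u$ of a $\BD$ function converge as $r\to0$ for $\Hcal^{n-1}$-almost every $x$. The same conclusions hold for the spaces $\BD^k$ of \cite{AR20}, and for $\nabla^{k-1}u$ when only $\partial_1^ku,\dots,\partial_n^ku$ are measures.

\subsection{The deviatoric strain}
For $n\ge3$, the operator $Eu-\frac1n(\operatorname{div}u)\,\mathrm{Id}$ is complex-elliptic but fails \eqref{eq:mix}; see \cite{AR20}. Theorems~\ref{thm:fine} and~\ref{thm:trace} apply to it, although it admits no one-dimensional slicing.

\subsection{An operator with infinite-dimensional kernel}
The operator $\nabla\Delta$ is elliptic but not complex-elliptic. It satisfies \eqref{eq:h}, because $\im\Abb(\xi)=\R\xi$. So, if $\Delta u\in\BV_\loc$, then $\Hcal^{n-1}$-almost every point is a Lebesgue point or a jump point of the full Hessian $\nabla^2u$.

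\section{Counterexamples}\label{sec:counter}

\begin{proposition}\label{prop:counter}
Let $\Acal$ be an elliptic operator that fails \eqref{eq:sc}. Then there are a ball $\Omega$ and $u\in\BV^\Acal(\Omega)$ such that $S_U\setminus J_U$ has positive measure both for $\Hcal^{n-1}$ and for $|\Acal u|$.
\end{proposition}

\begin{proof}
After a rotation, there is $P\ne0$ with $P\in\im\Abb(\xi)$ for all nonzero $\xi\in\R^2\times\{0\}$. Let $\sigma$ be the self-similar probability measure on the four-corner Cantor set $\mathcal C\subset\R^2$, with contraction ratio $1/4$. Let $\Phi$ be the parametrix from the proof of Lemma~\ref{lem:loc}, built for the restriction of $\Abb$ to $\R^2$. Regard $u=\Phi*(P\sigma)$ as a function on $\R^n$ that depends on two variables. Since $\Abb\Abb^\dagger P=P$ on $\R^2\setminus\{0\}$,
\[
\Acal u=P\,\sigma\otimes\Lcal^{n-2}+\text{a smooth function}.
\]
Let $\Omega$ be a ball that meets $\Sigma=\mathcal C\times\R^{n-2}$. Then $\Sigma\cap\Omega$ has positive measure for $\Hcal^{n-1}$ and for $|\Acal u|$.

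Suppose that $x\in\Sigma$ is a Lebesgue point or a jump point of $U$. Then $U(x+r\,\cdot)$ converges in $L^1_\loc$ to a function that is constant on two complementary half-spaces. So the rescalings of $\sigma\otimes\Lcal^{n-2}$ at $x$ converge to a measure carried by a hyperplane. However, by self-similarity, the rescaling with $r=4^{-j}$ dominates a translate of $\sigma\otimes\Lcal^{n-2}$ by a vector bounded independently of $j$. Hence the limit also dominates such a translate, and it is not carried by a hyperplane. This contradiction shows that $\Sigma\cap\Omega\subset S_U\setminus J_U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By Theorems~\ref{thm:fine} and~\ref{thm:trace}, (a) implies (b), (c) and (d). By Proposition~\ref{prop:counter}, each of (b) and (c) implies \eqref{eq:sc}. So does (d): by \cite[Prop.~1.3]{GRVS}, inequality \eqref{eq:trace} for the surface measures of all hyperplanes already forces \eqref{eq:sc}. If $n=2$, then \eqref{eq:sc} and \eqref{eq:h} are the same condition. If $k=1$, then an elliptic operator with \eqref{eq:sc} is complex-elliptic \cite[Thm.~1.4]{GRVS}, and Lemma~\ref{lem:C} gives \eqref{eq:h}.
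\end{proof}

\begin{thebibliography}{99}

\bibitem{ACD} L.~Ambrosio, A.~Coscia and G.~Dal Maso, \emph{Fine properties of functions with bounded deformation}, Arch. Rational Mech. Anal. \textbf{139} (1997), 201--238.

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AR20} A.~Arroyo-Rabasa, \emph{Slicing and fine properties for functions with bounded $\mathcal A$-variation}, arXiv:2009.13513 (2020).

\bibitem{AR26} A.~Arroyo-Rabasa, \emph{Complex-ellipticity, dimensional estimates and plane wave rigidity in $BV^{\mathbb A}$}, arXiv:2606.12061 (2026).

\bibitem{ADHR} A.~Arroyo-Rabasa, G.~De Philippis, J.~Hirsch and F.~Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. \textbf{29} (2019), 639--658.

\bibitem{AS} A.~Arroyo-Rabasa and A.~Skorobogatova, \emph{A look into some of the fine properties of functions with bounded $\mathcal A$-variation}, ESAIM Control Optim. Calc. Var. \textbf{31} (2025), Paper No.~50.

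\bibitem{ASW} R.~Ayoush, D.~Stolyarov and M.~Wojciechowski, \emph{Sobolev martingales}, Rev. Mat. Iberoam. \textbf{37} (2021), 1225--1246.

\bibitem{CT} A.~Chang and X.~Tolsa, \emph{Analytic capacity and projections}, J. Eur. Math. Soc. \textbf{22} (2020), 4121--4159.

\bibitem{Dab} D.~D\k{a}browski, \emph{Cones, rectifiability, and singular integral operators}, Rev. Mat. Iberoam. \textbf{38} (2022), 1287--1334; arXiv:2006.14432.

\bibitem{DPR} G.~De Philippis and F.~Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. (2) \textbf{184} (2016), 1017--1039.

\bibitem{DG} L.~Diening and F.~Gmeineder, \emph{Continuity points via Riesz potentials for $\mathbb C$-elliptic operators}, Q. J. Math. \textbf{71} (2020), 1201--1218.

\bibitem{GRVS} F.~Gmeineder, B.~Rai\c t\u a and J.~Van Schaftingen, \emph{On limiting trace inequalities for vectorial differential operators}, Indiana Univ. Math. J. \textbf{70} (2021), 2133--2176; arXiv:1903.08633.

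\bibitem{Kohn} R.~V. Kohn, \emph{New estimates for deformations in terms of their strains}, Ph.D. thesis, Princeton University, 1979.

\bibitem{MO} H.~Martikainen and T.~Orponen, \emph{Characterising the big pieces of Lipschitz graphs property using projections}, J. Eur. Math. Soc. \textbf{20} (2018), 1055--1073.

\bibitem{Mat} P.~Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{MZ} N.~G. Meyers and W.~P. Ziemer, \emph{Integral inequalities of Poincar\'e and Wirtinger type for BV functions}, Amer. J. Math. \textbf{99} (1977), 1345--1360.

\bibitem{NTV} F.~Nazarov, S.~Treil and A.~Volberg, \emph{Weak type estimates and Cotlar inequalities for Calder\'on--Zygmund operators on nonhomogeneous spaces}, Int. Math. Res. Not. (1998), no.~9, 463--487.

\bibitem{Sto} D.~Stolyarov, \emph{Hardy--Littlewood--Sobolev inequality for $p=1$}, Sb. Math. \textbf{213} (2022), 844--889.

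\bibitem{Tbook} X.~Tolsa, \emph{Analytic capacity, the Cauchy transform, and non-homogeneous Calder\'on--Zygmund theory}, Progr. Math. 307, Birkh\"auser, 2014.

\bibitem{Tjump} X.~Tolsa, \emph{Jump formulas for singular integrals and layer potentials on rectifiable sets}, Proc. Amer. Math. Soc. \textbf{148} (2020), 4755--4767.

\bibitem{VS} J.~Van Schaftingen, \emph{Limiting Sobolev inequalities for vector fields and canceling linear differential operators}, J. Eur. Math. Soc. \textbf{15} (2013), 877--921.

\end{thebibliography}
\end{document}
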